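\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{example}{Example}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{coro}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sig}{\hat{\Sigma}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Continuity of Lyapunov exponents]{Continuity of Lyapunov exponents for smooth cocycles of any dimension over expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all the Lyapunov exponents of a $C^\infty$ linear cocycle of any dimension over an expanding map depend continuously on the cocycle, the map and the equilibrium state. No bunching or irreducibility is assumed. In particular, the Lyapunov spectrum of the absolutely continuous invariant measure of a smooth expanding map is a continuous function of the map. In finite regularity the same holds under a non-uniform bunching condition, which extends a result of Freijo and Marin to every dimension.
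\end{abstract}

\maketitle

\section{Introduction}

The theorems of Furstenberg--Kesten \cite{FKe} and Oseledets \cite{O} attach Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$ to a $d$-dimensional linear cocycle over an ergodic system. The largest one is an infimum of continuous functions, so a small perturbation of the cocycle cannot increase it by much. The problem is to decide when it can drop.

Over an invertible base, Bochi \cite{Bo} showed that it usually does drop under $C^0$ perturbations. For i.i.d.\ products of matrices the situation is the opposite. Continuity was proved by Furstenberg and Kifer \cite{FKi} and Hennion \cite{H} under irreducibility, by Bocker and Viana \cite{BV} in dimension two, and by Avila, Eskin and Viana \cite{AEV} in general. See \cite{MV} for two-dimensional Markov products and \cite{Ba,BSTV} for recent quantitative results.

For H\"older cocycles over hyperbolic systems, the theory has relied on fiber-bunching, which asks the cocycle to be close to conformal and provides stable and unstable holonomies. Backes, Brown and Butler \cite{BBB} proved continuity among two-dimensional fiber-bunched cocycles. Duarte, Klein and Poletti \cite{DKP} obtained H\"older continuity in any dimension at fiber-bunched cocycles with pinching and twisting. Without bunching there are continuity points \cite{Bu2} and also discontinuity points \cite{BV,Bu1,MS}. The true role of this hypothesis is singled out in \cite{AEV} as one of the main open questions of the subject.

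When the base is an expanding map, the stable holonomy comes for free. Viana and Yang \cite{VY} found non-trivial $C^0$-continuity points in this setting, and Viana \cite{V2} conjectured that a single holonomy is enough for continuity. Freijo and Marin \cite{FM} confirmed this for H\"older perturbations of $SL(2,\R)$-cocycles that are non-uniformly fiber-bunched, that is, whose exponents are small compared with the expansion of the base.

We show that for smooth cocycles over expanding maps both restrictions, on the dimension and on the size of the exponents, can be removed.

\begin{theoA}
Let $f$ be a $C^\infty$ expanding map, $\mu$ the equilibrium state of a H\"older potential $\varphi$, and $A$ a $C^\infty$ linear cocycle of any dimension over $f$. Every Lyapunov exponent $\lambda_i(A,\mu)$ is a continuous function of $(f,\varphi,A)$.
\end{theoA}

The analogous statement over irrational rotations is false, by Wang and You \cite{WY}. Since the base is allowed to vary, Theorem A applies to the derivative cocycle.

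\begin{coro}
On a closed connected manifold of any dimension, each Lyapunov exponent of a $C^\infty$ expanding map, with respect to its absolutely continuous invariant measure or to its measure of maximal entropy, depends continuously on the map.
\end{coro}

For derivative cocycles, compare \cite{BBB}, which treats bunched two-dimensional unstable bundles. The entropic continuity theorems of \cite{BCS,BLT} concern the sum of the positive exponents. For an expanding map that sum is the integral of a continuous function, and the issue is to separate its terms.

Theorem A follows from a result in finite regularity, in which the order of differentiability takes the place of the H\"older exponent in the condition of \cite{FM}. Below, $\chi$ is the smallest Lyapunov exponent of $(f,\mu)$ and $c_d$ is an explicit constant with $c_2=c_3=1$.

\begin{theoB}
Let $r>0$ be a real number. If $A$ is a $d$-dimensional $C^r$ cocycle over an expanding map and $c_d(\lambda_1-\lambda_d)<r\chi$, then all the Lyapunov exponents are continuous at $A$ in the $C^r$ topology.
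\end{theoB}

Theorem C in the next section is the version for sub-shifts of finite type and cocycles with one H\"older holonomy. It contains the finitely supported case of \cite{AEV}, which we do not use.

The proof has two parts. First, we replace the missing unstable holonomy by smooth sections of the exterior powers, which are allowed to vanish. Expansion flattens high derivatives, and we show that this keeps the iterates of a section in a compact set most of the time. The use of smoothness to pay for large derivatives goes back to Yomdin \cite{Y}, but we need only an inequality of Lasota--Yorke type.

Second, as in \cite{FKi}, a discontinuity forces vectors to be trapped for long periods near an invariant sub-bundle of slow vectors, called the equator in \cite{AEV}. We prove that if $j$-planes are trapped, then so are $(j+1)$-planes, which is eventually absurd. The idea of raising the dimension by means of pairs of trajectories is due to \cite{AEV}, and the need for estimates that hold uniformly on all fibers is a lesson of \cite{BBB}. In place of the couplings and Margulis functions of those papers we use a second moment inequality.

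This second part compares two pasts with the same future, so it needs a stable holonomy. We make no claim about cocycles over Anosov diffeomorphisms without one, nor about $C^0$ perturbations. We do not know whether $c_d$ can be taken equal to $1$ for $d\geq4$.

\section{Preliminaries and statements}

Let $M$ be a closed connected Riemannian manifold. A $C^1$ map $f\colon M\to M$ is \emph{expanding} if $\sup_x|Df^N(x)^{-1}|<1$ for some $N$. Throughout, $|\cdot|$ is the Euclidean or operator norm and $|\cdot|_0$ is the supremum norm. A H\"older potential has a unique equilibrium state $\mu$, which is ergodic, and we set
$$\chi(f,\mu)=-\lim_{n\to\infty}\frac1n\int\log|Df^n(x)^{-1}|\,d\mu>0.$$

Let $\Sig\subset\{1,\dots,\ell\}^{\Z}$ be a transitive sub-shift of finite type and $\Sigma$ its one-sided version. Both shifts are denoted by $\sigma$. A point $\hat x\in\Sig$ has a \emph{past} $(x_n)_{n\leq0}$ and a \emph{future} $x=(x_n)_{n\geq0}\in\Sigma$. For $\rho\in(0,1)$, the distance $d_\rho$ between two sequences is $\rho^N$, where $N$ is the least $|n|$ at which they differ. We write $[x_0\dots x_n]$ for cylinders in $\Sigma$ and
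$$\tau_{x,n}\colon[x_n]\to[x_0\dots x_n]$$
for the inverse branch of $\sigma^n$. Birkhoff sums are denoted by $S_ng$.

\begin{defn}\label{lps}
We say that $\hat\mu_k\to\hat\mu$ \emph{with local product structure} if these are ergodic and fully supported invariant probability measures on $\Sig$, the convergence holds in the weak-$^*$ topology, and, on every set $\{x_0=i\}$, each of the measures has a density with respect to the product of its past and future marginals that is bounded away from $0$ and $\infty$ uniformly in $k$.
\end{defn}

Let $\mu_k$ and $\mu$ be the future marginals. Every cylinder has $\mu_k$-measure bounded below uniformly in $k$, and there is a constant $C_*$ with the following properties, for every $k$ and also in the limit.
\begin{enumerate}[label=(P\arabic*)]
\item Given the past, the conditional law of the future lies between $C_*^{-1}$ and $C_*$ times $\mu_k|_{[x_0]}$. Hence, for $D\subset[x_n]$,
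$$C_*^{-1}\mu_k(D)\leq\frac{\mu_k(\tau_{x,n}D)}{\mu_k[x_0\dots x_n]}\leq C_*\mu_k(D).$$
\item Given the future, the conditional law of the past is at most $C_*$ times its law given $x_0$, and at most $C_*$ times its unconditional law.
\end{enumerate}

\subsection{Linear cocycles.}

A \emph{linear cocycle} of dimension $d\geq2$ over $f$ is a self-map $A$ of a smooth real vector bundle of rank $d$ which covers $f$ and is a linear isomorphism on each fiber. Regularity and convergence are read in local trivializations. Over a shift, a cocycle is a continuous map $A$ into $GL(d,\R)$, and $A^n(x)=A(\sigma^{n-1}x)\cdots A(x)$. The Lyapunov exponents are $\lambda_1\geq\dots\geq\lambda_d$, repeated according to multiplicity.

We use the following standard facts, see \cite{V1}. The top exponent equals $\inf_n\frac1n\int\log|A^n|\,d\mu$, so it is upper semi-continuous in $(A,\mu)$. The exponents of the exterior power $\Lambda^jA$ are the sums $\lambda_{i_1}+\dots+\lambda_{i_j}$ with $i_1<\dots<i_j$. The subspaces
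$$V_x=\Big\{v:\limsup_n\tfrac1n\log|A^n(x)v|<\lambda_1\Big\}$$
satisfy $A(x)V_x=V_{\sigma x}$. For almost every $x$ we have $V_x\neq\R^d$ and
\begin{equation}\label{osel}
\lim_n\tfrac1n\log|A^n(x)w|=\lim_n\tfrac1n\log\dist(A^n(x)w,V_{\sigma^nx})=\lambda_1\quad\text{for all }w\notin V_x.
\end{equation}

Define
$$\Delta(A)=\sum_{i\leq d/2}(\lambda_i-\lambda_{d+1-i})\qquad\text{and}\qquad c_d=\Big\lfloor\frac d2\Big\rfloor\Big\lfloor\frac12\binom{d}{\lfloor d/2\rfloor}\Big\rfloor.$$
The extremal exponents of any $\Lambda^jA$ differ by at most $\Delta(A)$. Consequently,
\begin{equation}\label{cd}
\Delta(\Lambda^jA)\leq c_d(\lambda_1-\lambda_d)\quad\text{for }1\leq j\leq d.
\end{equation}

A \emph{uniform stable holonomy} for a cocycle $\hat A$ on $\Sig$ is a continuous map $(\hat x,\hat y)\mapsto H^s_{\hat x,\hat y}\in GL(d,\R)$, defined on the pairs with the same future, such that $H^s_{\hat y,\hat z}H^s_{\hat x,\hat y}=H^s_{\hat x,\hat z}$ and $H^s_{\sigma\hat x,\sigma\hat y}\hat A(\hat x)=\hat A(\hat y)H^s_{\hat x,\hat y}$.

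\subsection{Statement of the theorems.}

In the first two statements, $f_k$ and $f$ are expanding maps of $M$, the potentials $\varphi_k$ converge to $\varphi$ in some H\"older norm, $\mu_k$ and $\mu$ are the equilibrium states of $(f_k,\varphi_k)$ and $(f,\varphi)$, and $A_k$ and $A$ are cocycles over $f_k$ and $f$ on the same bundle of rank $d$.

\begin{theoA}
If $f_k\to f$ and $A_k\to A$ in the $C^\infty$ topology, then $\lambda_i(A_k,\mu_k)\to\lambda_i(A,\mu)$ for every $1\leq i\leq d$.
\end{theoA}

For $r>0$ write $r=r_0+\alpha$, with $r_0$ an integer and $0<\alpha\leq1$. By $C^r$ we mean that the derivatives of order $r_0$ are $\alpha$-H\"older. For integer $r$ this class contains the usual one.

\begin{theoB}
Suppose that $f_k\to f$ uniformly together with their continuous derivatives up to order $r_0+1$, that $A_k\to A$ uniformly, and that $\{A_k\}$ is bounded in $C^r$. If
$$c_d\big(\lambda_1(A,\mu)-\lambda_d(A,\mu)\big)<r\chi(f,\mu),$$
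then $\lambda_i(A_k,\mu_k)\to\lambda_i(A,\mu)$ for every $1\leq i\leq d$.
\end{theoB}

\begin{theoC}
Let $\alpha>0$ and let $\hat\mu_k\to\hat\mu$ with local product structure. Let $\hat A_k$ and $\hat A$ be $d$-dimensional cocycles on $\Sig$ with uniform stable holonomies $H^{s,k}$ and $H^s$. Suppose that $(\hat A_k,H^{s,k})\to(\hat A,H^s)$ uniformly, and that $\hat A_k$ and $H^{s,k}$ have bounded $\alpha$-H\"older constants for $d_\rho$. If
$$c_d\big(\lambda_1(\hat A,\hat\mu)-\lambda_d(\hat A,\hat\mu)\big)<\alpha\log(1/\rho),$$
then $\lambda_i(\hat A_k,\hat\mu_k)\to\lambda_i(\hat A,\hat\mu)$ for every $1\leq i\leq d$.
\end{theoC}

For $d=2$ the last inequality is the one in \cite{FM}, where the holonomies are only required to be continuous. Cocycles depending only on $x_0$ satisfy the hypotheses with $H^s=Id$ and $\alpha$ large.

\begin{example}
Let $f(x)=2x$ on $\R/\Z$ with Lebesgue measure. Take $b>\log2$, $a(x)=b(1-2\cos2\pi x)$ and $A=\operatorname{diag}(e^{a},e^{2a},\dots,e^{da})$. The exponents are $b,2b,\dots,db$, and their order is reversed at the fixed point $0$. Thus $A$ is reducible, is not non-uniformly fiber-bunched in the sense of \cite{FM}, and its Oseledets splitting is not dominated. These are the features of the discontinuity example of \cite{BV}. Nevertheless, $A$ is a $C^r$-continuity point for every $r>c_d(d-1)b/\log2$.
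\end{example}

\section{Contracting norms}

The three theorems will be reduced to one statement over $\Sigma$, in which smoothness is recorded by a sequence of norms. Fix $\hat\mu_k\to\hat\mu$ with local product structure.

\begin{defn}\label{norms}
For each $k$ and each symbol $i$, let $\|\cdot\|_k$ be a lower semi-continuous norm, with values in $[0,\infty]$, on the continuous functions on $[i]$. These norms \emph{contract at rate} $\beta\geq0$ if there are constants $\rho\in(0,1)$, $C\geq1$, $L\in\mathbb N$ and a continuous function $\theta\colon\Sigma\to(0,\frac12]$ with $\int\log\theta\,d\mu<-L\beta$ such that, for all $k$ and $x$,
\begin{enumerate}[label=\emph{(\alph*)}]
\item $|\phi|_0\leq\|\phi\|_k$, $\ \Lip(\phi)\leq C\|\phi\|_k$, $\ \|1\|_k\leq C$ and $\|\phi\psi\|_k\leq C\|\phi\|_k\|\psi\|_k$;
\item $\|\phi\circ\tau_{x,1}\|_k\leq C\|\phi\|_k$;
\item $\|\phi\circ\tau_{x,L}\|_k\leq\theta(x)\|\phi\|_k+C|\phi|_0$.
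\end{enumerate}
Lipschitz constants refer to $d_\rho$.
\end{defn}

The norm of a vector or matrix valued function is the sum of the norms of its coordinates. Properties (a)--(c) remain true with a larger $C$.

\begin{theo}\label{main}
Let $A_k\to A$ uniformly be cocycles on $\Sigma$. Suppose that the norms $\|\cdot\|_k$ contract at rate $\Delta(A)$ and that $\sup_{k,x}\|A_k\circ\tau_{x,1}\|_k<\infty$. Then $\lambda_1(A_k,\mu_k)\to\lambda_1(A,\mu)$.
\end{theo}

The hypotheses of Theorem \ref{main} are in force until the end of Section 7. They imply that $A$ is Lipschitz. We write $\lambda_1=\lambda_1(A,\mu)$ and $\Delta=\Delta(A)$. Constants never depend on $k$.

Two remarks will be used repeatedly. First, if continuous functions $g_k$ converge uniformly to $g$, the ergodic theorem and weak-$^*$ convergence give
\begin{equation}\label{erg}
\lim_{n\to\infty}\limsup_{k\to\infty}\mu_k\{S_ng_k\geq nb\}=0\quad\text{for every }b>\textstyle\int g\,d\mu.
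\end{equation}
Second, there are $q$ ways of cutting $n$ iterates into blocks of length $q$ and two shorter remainders. Suppose that for each of them a quantity is at most a constant plus the sum of $g(\sigma^ix)$ over the starting times $i$ of the blocks. Then it is at most $\frac1qS_ng(x)$ plus a constant. We call this \emph{averaging over the cuts}.

Fix $1\leq j\leq d$ and put $B_k=\Lambda^jA_k$ and $B=\Lambda^jA$.

\begin{lemma}\label{growth}
For every $\varepsilon>0$,
$$\lim_{n\to\infty}\limsup_{k\to\infty}\mu_k\big\{x:\|B_k^n\circ\tau_{x,n}\|_k\,|B_k^n(x)^{-1}|>e^{(\Delta+\varepsilon)n}\big\}=0.$$
\end{lemma}

\begin{proof}
The functions $\phi_n=\phi\circ\tau_{x,n}-\phi(x)$ satisfy $\|\phi_{n+L}\|_k\leq\frac12\|\phi_n\|_k+C^2\rho^n\|\phi\|_k$. Hence there are numbers $\varepsilon_n\to0$ such that
\begin{equation}\label{flat}
\|\phi\circ\tau_{x,n}\|_k\leq C|\phi(x)|+\varepsilon_n\|\phi\|_k.
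\end{equation}
Cut the product $B_k^n\circ\tau_{x,n}$ into blocks of length $q$. The block starting at time $i$ is $\phi\circ\tau_{\sigma^{i+q}x,\,n-i-q}$, where $\phi=B_k^q\circ\tau_{\sigma^ix,q}$ has norm bounded in terms of $q$. By \eqref{flat}, all the blocks have bounded norm, and all but a bounded number have norm at most $2C|B_k^q(\sigma^ix)|$. Averaging over the cuts,
$$\log\big(\|B_k^n\circ\tau_{x,n}\|_k\,|B_k^n(x)^{-1}|\big)\leq\tfrac1qS_ng_k(x)+C_q,\qquad g_k=\log\big(2C^2|B_k^q|\,|(B_k^q)^{-1}|\big).$$
For large $q$, the limit $g$ of $g_k$ satisfies $\frac1q\int g\,d\mu<\Delta+\varepsilon$. Now apply \eqref{erg}.
\end{proof}

Let $\cY_j$ be the Polish space of pairs $(x,\zeta)$, where $x\in\Sigma$ and $\zeta\colon[x_0]\to\Lambda^j\R^d$ is a continuous \emph{section} such that $|\zeta|_0=1$ and $\zeta(x)$ is a non-zero decomposable vector. The section may vanish at other points. Let $F(x,\zeta)\subset\R^d$ be the $j$-plane defined by $\zeta(x)$. Set
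$$\cL_k(x,\zeta)=\Big(\sigma x,\ \frac{(B_k\zeta)\circ\tau_{x,1}}{|(B_k\zeta)\circ\tau_{x,1}|_0}\Big),\qquad\Phi_k(x,\zeta)=\log\frac{|B_k(x)\zeta(x)|}{|\zeta(x)|},$$
and define $\cL$ and $\Phi$ in the same way from $B$. These maps are continuous, $\Phi_k\to\Phi$ uniformly, and $\cL_k\to\cL$ uniformly on compact sets. The irregularity of a section near $x$ is measured by
$$X_k(x,\zeta)=\log\frac{\|\zeta\|_k}{|\zeta(x)|}\geq0.$$
The next proposition says that $X_k$ tends to decrease when it is large. It is our substitute for the unstable holonomy.

\begin{prop}\label{drift}
There are $C_1\geq\gamma>0$ such that $X_k\circ\cL_k\leq X_k+C_1$ and the following holds. For every $\eta>0$ there is $n\geq1$ such that, for all large $k$ and every section $\zeta$ of finite norm,
$$\mu_k\big\{x:X_k(x,\zeta)\geq C_1n\ \text{ and }\ X_k(\cL_k^n(x,\zeta))>X_k(x,\zeta)-\gamma n\big\}<\eta.$$
\end{prop}

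\begin{proof}
The first assertion follows from (a) and (b). Choose $\gamma>0$ and $\theta_0\in(0,\frac12)$ so small that $\theta'=\theta+\theta_0$ and $\beta=\Delta+3\gamma$ satisfy $\int\log\theta'\,d\mu<-L\beta$. We may assume $C_1\geq\beta$. Choose $L'$ with $C^2\rho^{L'}\leq\theta_0$.

Rescale $\zeta$ so that $\|\zeta\|_k=1$, and put $\delta=e^{-\beta n}$. The set $D=\{|\zeta|\leq\delta\}$ contains every $x$ with $X_k(x,\zeta)\geq C_1n$. Call a cylinder \emph{porous} if it meets $D$ and has a sub-cylinder, longer by $L'$ symbols, that misses $D$. Choose one such \emph{hole} in each porous cylinder.

A point lies in at most $L'$ holes, because the lengths of a hole and of its porous cylinder must enclose the length of the first cylinder around that point that misses $D$. By (P1), a hole carries at least a fixed fraction $c$ of the measure of its cylinder. Thus the measures of all porous cylinders add up to at most $L'/c$. So there is $J$, depending only on $\eta$, such that every point outside a set of measure $\eta/2$ lies in at most $J$ porous cylinders.

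Let $x\in D$ be such a point and $\zeta_i=\zeta\circ\tau_{x,i}$. If $[x_0\dots x_i]$ is not porous, every point of $[x_i]$ is within $\rho^{L'}$ of a point where $|\zeta_i|\leq\delta$. Then $|\zeta_i|_0\leq\delta+C\rho^{L'}\|\zeta_i\|_k$, and (c) gives
$$\|\zeta_{i+L}\|_k\leq\theta'(\sigma^ix)\|\zeta_i\|_k+C\delta.$$
If it is porous, (b) gives the same bound multiplied by $C^L/\theta_0$. Iterating along the best of the $L$ cuts, and using $\theta'\leq1$, we get
$$\|\zeta_n\|_k\leq C_J\big(e^{\frac1LS_n\log\theta'(x)}+n\delta\big).$$
Take $n$ and then $k$ large. By \eqref{erg} and Lemma \ref{growth}, outside a further set of measure less than $\eta/2$, which does not depend on $\zeta$,
\begin{align*}
X_k(\cL_k^n(x,\zeta))-X_k(x,\zeta)&\leq\log\big(C\,\|B_k^n\circ\tau_{x,n}\|_k\,|B_k^n(x)^{-1}|\,\|\zeta_n\|_k\big)\\
&\leq(\Delta+\gamma-\beta)n+\log\big(CC_J(n+1)\big)\leq-\gamma n.\qedhere
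\end{align*}
\end{proof}

\section{Tame fields}

We will follow a section along an orbit and replace it from time to time by a new one, which may be chosen at random. Let $Z$ be a Polish space with probability measures $\nu_k$, and let
$$\Omega=\Sig\times Z^{\Z},\qquad P_k=\hat\mu_k\times\nu_k^{\Z}.$$
The shift $\sigma$ on $\Omega$ is ergodic for $P_k$. For $p=(\hat x,z)$ we call $z$ the \emph{noise}. The past of $\hat x$ together with the whole of $z$ is the \emph{history} of $p$. Properties (P1) and (P2) hold with histories in place of pasts. The \emph{$H$-cell} of $p$ consists of the points with the same noise and the same symbols $x_n$, $n\leq H$.

A \emph{field} of rank $j$ is a Borel map that assigns to each $p$ either $\zeta_k(p)=0$ or a section $\zeta_k(p)$ of finite norm with $Y_k(p)=(x,\zeta_k(p))\in\cY_j$. We write $X_k(p)=X_k(Y_k(p))$, and $X_k(p)=0$ if $\zeta_k(p)=0$.

\begin{defn}\label{tame}
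A sequence of Borel functions $g_k\colon\Omega\to[0,\infty]$ is \emph{tempered} if, for every $\varepsilon>0$,
$$\lim_{K\to\infty}\limsup_{k\to\infty}P_k\{p:g_k(\sigma^{-n}p)>K+\varepsilon n\text{ for some }n\geq0\}=0.$$
A sequence of fields $\zeta_k$ is \emph{tame} if $X_k$ is tempered and there is a tempered sequence $h_k$ such that $\zeta_k$ is constant on the $H$-cell of $p$ whenever $H\geq h_k(p)$.
\end{defn}

Sums and positive multiples of tempered sequences are tempered. So is any sequence with uniform exponential tails, by a union bound.

Let $\xi_k$ be fields such that $R_k=\{\xi_k\neq0\}$ has positive measure. We call $\xi_k$ the \emph{seeds} and the points of $R_k$ \emph{births}. For almost every $p$ there is a least $b=b(p)\geq0$ with $\sigma^{-b}p\in R_k$. The field $\zeta_k$ \emph{generated} by $\xi_k$ is obtained at $p$ by applying $\cL_k^b$ to the seed at $\sigma^{-b}p$. It is $0$ on the null set where $b$ is undefined. Thus, almost everywhere,
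\begin{equation}\label{evol}
Y_k(p)=\cL_kY_k(\sigma^{-1}p)\quad\text{if }p\notin R_k.
\end{equation}

\begin{prop}\label{generate}
Tame seeds generate a tame sequence of fields.
\end{prop}

\begin{proof}
Let $X_k^*$ and $h_k^*$ be the functions attached to the seeds. The map $\sigma^{-n}$ sends $H$-cells to $(H+n)$-cells. So both $b$ and $\zeta_k$ are constant on the $H$-cell of $p$ when
$$H\geq h_k(p):=\sup_{n\geq0}\big(h_k^*(\sigma^{-n}p)-n\big).$$
The sequence $h_k$ is tempered because $h_k^*$ is.

It remains to treat $X_k$. Fix $0<\varepsilon<\gamma/2$ and $\eta_0>0$. For $\eta$ and $n$ as in Proposition \ref{drift}, let
$$\mathcal B_k=\{p:X_k(p)\geq C_1n\ \text{ and }\ X_k(\cL_k^nY_k(p))>X_k(p)-\gamma n\}.$$
On $\{h_k\leq H\}$, the section $\zeta_k(p)$ belongs to a list of at most $\ell^H$ sections determined by the history. By (P1),
$$P_k(\mathcal B_k)\leq P_k\{h_k>H\}+C_*\ell^H\eta.$$
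Choosing first $H$ and then $\eta$, we make this less than $\eta_0\varepsilon/(2C_1)$ for large $k$. This fixes $n$. By the maximal inequality for $\sigma^{-n}$ and the tameness of the seeds, there is $K$ such that, outside a set of measure $2\eta_0$,
\begin{gather*}
\#\{1\leq i\leq a:\sigma^{-in}p\in\mathcal B_k\}\leq\frac{\varepsilon a}{2C_1}\quad\text{for all }a\geq1,\\
X_k^*(\sigma^{-l}p)\leq K+\varepsilon l\quad\text{for all }l\geq0.
\end{gather*}

Fix such a point $p$. If there is no birth among $\sigma p',\dots,\sigma^np'$, then
$$X_k(\sigma^np')\leq\max\big\{2C_1n,\ X_k(p')-\gamma n+2C_1n\,1_{\mathcal B_k}(p')\big\}.$$
Let $l\geq0$ be a multiple of $n$, $b=b(\sigma^{-l}p)$ and $a=\lfloor b/n\rfloor$. We have $X_k(\sigma^{-l-an}p)\leq X_k^*(\sigma^{-l-b}p)+C_1n$. Applying the previous inequality $a$ times,
\begin{align*}
X_k(\sigma^{-l}p)&\leq\max_{0\leq i\leq a}\big(2C_1n+K+\varepsilon(l+in+n)-\gamma in+\varepsilon(l+in)\big)\\
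&\leq K+3C_1n+2\varepsilon l.
\end{align*}
Any other time comes fewer than $n$ steps after the latest birth or multiple of $n$, and $X_k$ grows by at most $C_1$ per step. Hence $X_k(\sigma^{-l}p)\leq K+5C_1n+2\varepsilon l$ for all $l\geq0$.
\end{proof}

\section{Limit of tame fields}

The following measures play the role of the $u$-states of \cite{BGV}.

\begin{defn}
A \emph{$u$-state} is a finite $\cL$-invariant measure on $\cY_j$ that is carried by Lipschitz sections and is absolutely continuous with respect to $\mu\times\nu$, for some finite measure $\nu$ on the space of sections.
\end{defn}

The restriction of a $u$-state to a Borel set $D=\cL^{-1}D$ is a $u$-state. By ergodicity, a $u$-state projects to a multiple of $\mu$.

\begin{lemma}\label{saturate}
Let $m$ be a $u$-state and $D\subset\cY_j$ a Borel set of full $m$-measure. For $m$-almost every $(x,\zeta)$, we have $(y,\zeta)\in D$ for $\mu$-almost every $y\in[x_0]$.
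\end{lemma}

\begin{proof}
Put $u(x,\zeta)=\mu\{y\in[x_0]:(y,\zeta)\notin D\}$ and $D'=\bigcap_{n\geq0}\cL^{-n}D$. By martingale convergence and absolute continuity, for $m$-almost every $(x,\zeta)$ the proportion of $y\in[x_0\dots x_n]$ with $(y,\zeta)\in D'$ tends to $1$. For these $y$, the pair $\cL^n(y,\zeta)$ lies in $D$ and has the same section as $\cL^n(x,\zeta)$. By (P1), $u\circ\cL^n\to0$ almost everywhere. Since $m$ is invariant, $\int u\,dm=0$.
\end{proof}

\begin{prop}\label{limit}
Let $\zeta_k$ be generated by tame seeds. Then the laws $(Y_k)_*P_k$ are relatively compact. If $J_k\subset\Omega$ satisfy
$$P_k(J_k\triangle\sigma^{-1}J_k)\to0\quad\text{and}\quad P_k(J_k\cap R_k)\to0,$$
then every limit of $(Y_k)_*(P_k|_{J_k})$ is a $u$-state.
\end{prop}

\begin{proof}
If $X_k(x,\zeta)\leq K$, then $\Lip(\zeta)\leq Ce^K$ and $|\zeta(x)|\geq e^{-K}$. These two conditions define a compact subset of $\cY_j$. By Proposition \ref{generate} the laws are tight, and their limits are carried by Lipschitz sections.

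Using again the list of $\ell^H$ sections and (P1), the law of $Y_k$ restricted to $\{X_k\leq K,\ h_k\leq H\}$ is at most $\mu_k\times\nu_k'$, where $\nu_k'$ has mass at most $C_*\ell^H$ and lives on a fixed compact set. So a limit is bounded by a product $\mu\times\nu'$ plus a measure of arbitrarily small mass. A countable weighted sum of the measures $\nu'$ gives absolute continuity.

Finally, let $g$ be bounded and continuous. By \eqref{evol} and tightness,
$$\int_{J_k}g(Y_k)\,dP_k=\int_{\sigma^{-1}J_k}g(\cL_kY_k)\,dP_k+o(1)=\int_{J_k}g(\cL Y_k)\,dP_k+o(1).$$
Thus the limit is invariant.
\end{proof}

\section{Characterization of discontinuity points}

Define the \emph{equator} $E$ by
$$E_x=\{v(x):\ v\colon\Sigma\to\R^d\text{ is Lipschitz and }v(y)\in V_y\text{ for }\mu\text{-almost every }y\}.$$

\begin{prop}\label{equator}
The equator is a Lipschitz $A$-invariant sub-bundle, and $E_x\subset V_x$ almost everywhere. If $m$ is a $u$-state, then for $m$-almost every $(x,\zeta)$ either $F(x,\zeta)\subset E_x$ or $F(x,\zeta)\not\subset V_x$.
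\end{prop}

\begin{proof}
By (P1), the branches of $\sigma$ preserve null sets. So if $v$ is as in the definition, the same is true of $(Av)\circ\tau_{x,1}$ on $[x_1]$ and of $A^{-1}(v\circ\sigma)$ on $[x_0x_1]$, both extended by zero. Hence $A(x)E_x=E_{\sigma x}$ for every $x$. The set where $\dim E_x$ is maximal is open and forward invariant, so it is all of $\Sigma$ by transitivity. Therefore $E$ has local frames made of Lipschitz maps that lie in $V$ almost everywhere. This proves the first assertion.

For the second, restrict $m$ to the invariant set $\{F(x,\zeta)\subset V_x\}$. By Lemma \ref{saturate}, almost every section $\zeta$ satisfies $\zeta(y)\in\Lambda^jV_y$ for almost every $y$. The contractions of $\zeta$ with constant $(j-1)$-covectors are then Lipschitz maps that lie in $V$ almost everywhere. Their values at $x$ belong to $E_x$ and span $F(x,\zeta)$.
\end{proof}

In particular $\dim E<d$. Define the \emph{slope}
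$$s(x,\zeta)=\frac{\dist(\zeta(x),\Lambda^jE_x)}{|\zeta(x)|}.$$
It is a Lipschitz function of $x$ and of the plane $F=F(x,\zeta)$, and it vanishes exactly when $F\subset E_x$. Moreover, $\sqrt{1-s^2}$ is the Jacobian of the orthogonal projection from $F$ to $E_x$, so \emph{enlarging a plane does not decrease its slope}. Since $E$ is invariant, there are $\Gamma\geq1$ and $\delta_k\to0$ with
\begin{equation}\label{slope}
s\circ\cL_k\leq\Gamma s+\delta_k\qquad\text{and}\qquad s\leq\Gamma\,s\circ\cL_k+\delta_k.
\end{equation}
For a field we write $s_k(p)$ and $F_k(p)$ for the values at $Y_k(p)$. For each $1\leq j\leq d$, fix a locally constant map $x\mapsto e_j(x)$ into the unit decomposable $j$-vectors, with slope at least $\frac12$. We regard each $e_j(x)$ as a constant section.

\begin{defn}\label{trap}
A \emph{trap of rank $j$} is a sequence of fields of rank $j$, defined along a subsequence of the indices $k$ and generated by tame seeds, such that
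\begin{enumerate}[label=\emph{(\roman*)}]
\item there is $\omega_*>0$ with $s_k\geq\omega_*$ on $R_k$;
\item the laws of $Y_k$ converge to a measure $m$ with $\kappa:=m\{s=0\}>0$.
\end{enumerate}
\end{defn}

Thus the planes of a trap are born away from the equator, but spend a definite fraction of the time arbitrarily close to it. Clearly $j\leq\dim E$.

\begin{prop}\label{first}
If $\lambda_1(A_k,\mu_k)$ does not converge to $\lambda_1$, then there is a trap of rank $1$.
\end{prop}

\begin{proof}
By semi-continuity, we may assume that $\lambda_1(A_k,\mu_k)\to\lambda'<\lambda_1$. Choose $n_k$ with $\frac1{n_k}\int\log|A_k^{n_k}|\,d\mu_k\to\lambda'$. Let the noise take the value $1$ with probability $1/(kn_k)$ and the value $0$ otherwise. Take the seed $e_1(x)$ on $R_k=\{z_0=1\}$. These seeds are tame and satisfy (i).

Outside a set of measure $1/k$ there is no birth in the next $n_k$ steps, and then $S_{n_k}(\Phi_k\circ Y_k)\leq\log|A_k^{n_k}|$. Hence $\limsup_k\int\Phi_k(Y_k)\,dP_k\leq\lambda'$. By Proposition \ref{limit} with $J_k=\Omega$, a subsequence of the laws converges to a $u$-state $m$, and $\int\Phi\,dm\leq\lambda'$.

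If $m\{s=0\}=0$, then $\zeta(x)\notin V_x$ almost everywhere, by Proposition \ref{equator}. The ergodic theorem and \eqref{osel} would give $\int\Phi\,dm=\lambda_1$, a contradiction.
\end{proof}

\section{Traps of higher rank}

This section contains the main step.

\begin{prop}\label{step}
If there is a trap of rank $j$, then there is a trap of rank $j+1$.
\end{prop}

Fix a trap of rank $j$, with the notation of Definition \ref{trap}. We first show that, whatever the future, few planes are at an intermediate distance from the equator. We deduce that a plane entering the trap often meets another one, coming from an independent past, which is much closer to the equator and stays trapped for as long. A vector of the second plane is then added to the first.

\subsection{Separation from the equator.}

Choose $\varepsilon_k\to0$ so slowly that the sets
$$O_k=\{s_k\leq\varepsilon_k\}$$
satisfy $P_k(O_k)\to\kappa$. The laws of $Y_k$ restricted to $O_k$ converge to $m|_{\{s=0\}}$. For large $k$ the set $O_k$ contains no births. By \eqref{slope}, both $O_k$ and $\sigma^{-1}O_k$ lie in $\{s_k\leq\Gamma\varepsilon_k+\delta_k\}$, whose measure is at most $\kappa+o(1)$. So Proposition \ref{limit} shows that $m|_{\{s=0\}}$ is a $u$-state. By Lemma \ref{saturate} and the full support of $\mu$, the continuous function
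$$D(x,\zeta)=\max_{y\in[x_0]}\dist(\zeta(y),\Lambda^jE_y)$$
vanishes $m$-almost everywhere on $\{s=0\}$.

\begin{lemma}\label{separate}
Given $\eta>0$, there is $K$ such that the following holds for every small $\omega>0$ and then for all large $k$. There are a set $N_k\subset\Omega$ with $P_k(N_k)<\eta$ and sections $\bar\zeta_k(p)$ with $|\bar\zeta_k(p)|_0\leq1$ and $\|\bar\zeta_k(p)\|_k\leq e^K$, both depending only on the history, such that every $p\notin N_k$ with $s_k(p)<3\Gamma\omega$ satisfies
$$s_k(p)<\omega/2,\qquad X_k(p)\leq K,\qquad\zeta_k(p)=\bar\zeta_k(p).$$
\end{lemma}

\begin{proof}
Choose $0<\omega_0<\omega_*$ with $m\{0<s\leq2\omega_0\}<\eta/2$. Choose $K_0$ and $H$ with
$$\limsup_kP_k\{X_k>K_0\text{ or }h_k>H\}<\eta/2.$$
Increase $H$ so that, whenever $X_k(p)\leq K_0$ and $h_k(p)\leq H$, we have $X_k\leq K_0+1$ and $|s_k-s_k(p)|<\omega_0$ on the whole $H$-cell of $p$. Put $K=K_0+1+C_1H$. Take any $\omega$ with $4\Gamma^{H+1}\omega<\omega_0$, and then $\omega'>0$ with $\Gamma^He^{K_0+1}\omega'<\omega/4$.

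Call an $H$-cell \emph{good} if it contains a point where
$$X_k\leq K_0,\qquad h_k\leq H,\qquad\text{and}\qquad s_k>2\omega_0\ \text{ or }\ D(Y_k)<\omega'.$$
The closed set $\{s\leq2\omega_0,\ D\geq\omega'\}$ has $m$-measure less than $\eta/2$. So for large $k$ the union of the good cells, which is analytic and hence measurable, has measure greater than $1-\eta$. Let $N_k$ be the image under $\sigma^H$ of its complement. It depends only on the history.

Let $p\notin N_k$ with $s_k(p)<3\Gamma\omega$. By (i), \eqref{evol} and \eqref{slope}, we find successively that $p,\sigma^{-1}p,\dots,\sigma^{-H}p$ have slope less than $\omega_0$ and are not births. Thus $Y_k(p)=\cL_k^HY_k(\sigma^{-H}p)$, and $X_k(p)\leq K$. The $H$-cell of $\sigma^{-H}p$ is good and contains a point of slope less than $\omega_0$, so its section satisfies $D<\omega'$. Therefore $s_k(\sigma^{-H}p)\leq e^{K_0+1}\omega'$, and \eqref{slope} gives $s_k(p)<\omega/2$.

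To define $\bar\zeta_k(p)$ for all $p$, let $\zeta$ be the value of $\zeta_k$ at a point of the $H$-cell of $\sigma^{-H}p$, chosen as a Borel function of the cell. Normalize $(B_k^H\zeta)\circ\tau$, where $\tau$ is the inverse branch given by $x_{-H}\dots x_0$. Use $0$ instead if this section is zero or the result has norm greater than $e^K$.
\end{proof}

We now fix the constants. Since $E\neq0$ and $E\subset V$, there are $q\geq1$ and $\gamma_0>0$ such that
\begin{equation}\label{gap}
g(x)=1+\log\big|A^q(x)|_{E_x}\big|\quad\text{satisfies}\quad\frac1q\int g\,d\mu\leq\lambda_1-\gamma_0.
\end{equation}
Let $C_2$ bound $|\lambda_1|$ and $2|\Phi|$ in all ranks. Put
$$\eta=\frac{\kappa^2}{12C_*},\qquad\kappa_0=\frac{\kappa^2}{3\cdot2^dC_*},$$
and let $K$ be given by Lemma \ref{separate}. Take $\omega<\frac12$ small enough for that lemma, with $3\Gamma\omega<\omega_*$, and such that
\begin{equation}\label{small}
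2C_2\,m\{0<s\leq3\Gamma\omega\}<\gamma_0\kappa_0
\end{equation}
and, for large $k$,
\begin{equation}\label{slow}
|A_k^q(x)v|\leq e^{g(x)}|v|\quad\text{whenever }\dist(v,E_x)\leq2\omega|v|.
\end{equation}

\subsection{The second moment inequality.}

Add to the noise independent variables $t_n$, $n\in\Z$, uniform in $[1,2]$, and let
$$U=\{s_k<t_0\,\omega\}.$$
The threshold is random so that it is rarely very close to $s_k$. We omit the index $k$ from the new sets. Define $U_0=O_k\subset U$ and, for $n\geq1$,
$$U_n=\sigma^{-1}U_{n-1}\cap U,\qquad I_n=\sigma^{-1}U_{n-1}\setminus U.$$
A point of $I_n$ is about to enter $U$, and it stays there until time $n$, when it is in $O_k$. The complement of $U$ contains $R_k$, so it has positive measure. By ergodicity, $P_k(U_n)\to0$ and the sets $\sigma^nI_n$ partition $O_k$ up to measure zero.

There are no births in $U$. So \eqref{slope} gives
\begin{equation}\label{entry}
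\omega\leq s_k<3\Gamma\omega\quad\text{on }I_n,
\end{equation}
and also $\omega\leq\Gamma^n(\varepsilon_k+n\delta_k)$ if $I_n\neq\emptyset$. Hence there are $n_k\to\infty$ such that $I_n=\emptyset$ for $n<n_k$.

\begin{lemma}\label{moment}
For large $k$,
$$\sum_{n\geq1}\int P_k(I_n\mid x)\,P_k(U_n\setminus N_k\mid x)\,d\mu_k(x)\geq\frac{\kappa^2}3,$$
where the conditioning is on the future.
\end{lemma}

\begin{proof}
Put $u_n=P_k(U_n\mid x)$ and $i_n=P_k(I_n\mid x)$. Then $u_n+i_n=P_k(\sigma^{-1}U_{n-1}\mid x)$, and the conditional expectation of this function given $\sigma x$ is $u_{n-1}(\sigma x)$. By Jensen's inequality, $\int u_{n-1}^2\leq\int(u_n+i_n)^2$. Summing over $n$ and using $\int u_n^2\to0$,
$$P_k(O_k)^2\leq\int u_0^2\,d\mu_k\leq\sum_{n\geq1}\int i_n(2u_n+i_n)\,d\mu_k.$$
Since $N_k$ depends only on the history, (P2) gives $P_k(N_k\mid x)\leq C_*\eta$ for almost every $x$. By \eqref{entry} and Lemma \ref{separate}, $I_n\subset N_k$. Therefore
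$$2u_n+i_n\leq2P_k(U_n\setminus N_k\mid x)+3C_*\eta.$$
As $\sum_n\int i_n\leq1$, $3C_*\eta=\kappa^2/4$ and $P_k(O_k)\to\kappa$, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{step}.}

For $Q\subset\{1,\dots,d\}$ with $j-1$ elements, let $\iota_Q\colon\Lambda^j\R^d\to\R^d$ be the contraction with the corresponding coordinate covector. If $\xi\neq0$ is decomposable, the vectors $\iota_Q\xi$ span its plane. Two $j$-planes with different slopes are different. So by compactness there is $c>0$ such that
\begin{equation}\label{transv}
\max_Q\dist(\iota_Q\xi,F)>2c
\end{equation}
whenever, at some point $x$, the $j$-plane $F$ has slope at least $\omega$ and $\xi$ is a decomposable $j$-vector with slope at most $\omega/2$ and $e^{-K}\leq|\xi|\leq1$.

\subsubsection*{The new seeds.}
Enlarge the noise once more. At each time, and independently of everything else, draw a uniformly distributed set $Q$. For each symbol $i$, also draw a history of the original space $\Omega$, with its law given $x_0=i$.

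The \emph{partner} of $p$ is the point $p'$ of the original space that has the same future as $p$ and the history drawn at time $0$ for the symbol $x_0$. With the set $Q$ drawn at time $0$, put
$$v_p=\iota_Q\,\bar\zeta_k(p')\colon[x_0]\to\R^d,\qquad a_k(p)=\dist(v_p(x),F_k(p)).$$
The map $v_p$ depends only on $x_0$ and the noise. It satisfies $|v_p|_0\leq1$ and $\|v_p\|_k\leq e^K$. Since $j\leq\dim E<d$, we can define seeds of rank $j+1$ by
$$\xi_k(p)=\begin{cases}
0&\text{if }p\in U,\\
\zeta_k(p)\wedge v_p,\text{ normalized,}&\text{if }p\notin U\text{ and }a_k(p)>t_0c,\\
e_{j+1}(x)&\text{otherwise.}
\end{cases}$$
Every non-zero seed has slope at least $\omega$, because in the second case its plane contains $F_k(p)$.

These seeds are tame. Indeed, $X_k(x,\xi_k(p))$ exceeds $X_k(p)$ by at most a constant. If $H\geq h_k(p)$, then $s_k$ and $a_k$ vary by at most a constant times $e^{X_k(p)}\rho^H$ on the $H$-cell of $p$. So $\xi_k$ is constant on that cell as soon as
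$$H\geq h_k+C'\Big(1+X_k+\log^+\frac1{|s_k-t_0\omega|}+\log^+\frac1{|a_k-t_0c|}\Big)$$
at $p$, for a suitable constant $C'$. The last two terms have uniform exponential tails, since $t_0$ is independent of $s_k$ and $a_k$. Hence the right-hand side is tempered.

Let $Y_k'$ correspond to the field generated by $\xi_k$. Along a subsequence its laws converge to a measure $m'$. It remains to prove that $m'\{s=0\}>0$.

\subsubsection*{Long successful excursions.}
Let $G_n$ be the set of $p\in I_n$ such that
$$p'\notin N_k,\qquad s_k(\sigma^ip')<2\omega\ \text{ for }0\leq i\leq n,\qquad a_k(p)>2c.$$
Condition on the original variables and on the thresholds, which determine whether $p\in I_n$. By (P2), the first two requirements hold with probability at least $C_*^{-1}P_k(U_n\setminus N_k\mid x)$. When they hold, Lemma \ref{separate} gives $s_k(p')<\omega/2$, $X_k(p')\leq K$ and $\bar\zeta_k(p')=\zeta_k(p')$. By \eqref{entry} and \eqref{transv}, the third requirement then holds for at least one $Q$. Lemma \ref{moment} yields
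$$\sum_nP_k(G_n)\geq\kappa_0.$$

Let $G=\bigcup_nG_n$ and $N(p)=\max\{n:p\in G_n\}$, which is finite almost everywhere on $G$. Put
$$J_k=\{\sigma^ip:p\in G,\ 0\leq i\leq N(p)\}.$$
These orbit segments are disjoint, since each one starts outside $U$ and then stays in $U$. They are longer than $n_k$, so $P_k(G)\to0$ and $P_k(J_k\triangle\sigma^{-1}J_k)\to0$. Moreover, $J_k$ contains the disjoint sets $\sigma^nG_n$, so $P_k(J_k)\geq\kappa_0$. Neither field has births in $J_k\setminus G$.

Let $\widetilde m$ be a limit of the joint laws of $(Y_k,Y_k')$ restricted to $J_k$. Its mass $|\widetilde m|$ is at least $\kappa_0$. By Proposition \ref{limit} and its proof, $\widetilde m$ is invariant under $\cL\times\cL$ and its marginals are $u$-states. The first marginal is at most $m$ and is carried by $\{s\leq3\Gamma\omega\}$. The second is at most $m'$. For almost every pair $(Y,Y')$, the base points agree and $F(Y)\subset F(Y')$.

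We estimate in two ways the integral of
$$\Psi(Y,Y')=\Phi(Y')-\Phi(Y),$$
which measures the expansion of the line $F(Y')/F(Y)$.

\subsubsection*{The upper bound.}
Let $p\in G$, $N=N(p)$ and $v=v_p(x)$. The seed at $p$ is $\zeta_k(p)\wedge v_p$. Hence the sum of $\Phi_k(Y_k')-\Phi_k(Y_k)$ over $p,\dots,\sigma^{N-1}p$ equals
$$\log\frac{\dist(A_k^N(x)v,\,A_k^N(x)F_k(p))}{\dist(v,F_k(p))}\leq\log|A_k^N(x)v|-\log c.$$
The orbit of the partner has no births up to time $N$, so $A_k^i(x)v\in F_k(\sigma^ip')$ for $0\leq i\leq N$. These vectors therefore have slope less than $2\omega$. By \eqref{slow} and averaging over the cuts, $\log|A_k^N(x)v|$ is at most $\frac1qS_Ng(x)$ plus a constant.

Integrate over $G$ and let $k\to\infty$. The constants disappear because $P_k(G)\to0$. Since $\widetilde m$ projects to $|\widetilde m|\mu$, we obtain from \eqref{gap} that
\begin{equation}\label{upper}
\int\Psi\,d\widetilde m\leq(\lambda_1-\gamma_0)|\widetilde m|.
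\end{equation}

\subsubsection*{The lower bound.}
Suppose that $m'\{s=0\}=0$. By Proposition \ref{equator}, for $\widetilde m$-almost every pair there is $w\in F(Y')\setminus V_x$. On the invariant set $\{s(Y)=0\}$ we have $F(Y)\subset E_x\subset V_x$ almost everywhere. There, the $n$-th Birkhoff sum of $\Psi$ differs by a constant from $\log\dist(A^n(x)w,A^n(x)F(Y))$, and
$$\dist(A^n(x)w,V_{\sigma^nx})\leq\dist(A^n(x)w,A^n(x)F(Y))\leq|A^n(x)w|.$$
By \eqref{osel}, the Birkhoff average of $\Psi$ on this set is $\lambda_1$. Its complement has measure at most $m\{0<s\leq3\Gamma\omega\}$. Thus \eqref{small} gives
$$\int\Psi\,d\widetilde m>\lambda_1|\widetilde m|-\gamma_0\kappa_0\geq(\lambda_1-\gamma_0)|\widetilde m|,$$
which contradicts \eqref{upper}. Hence $m'\{s=0\}>0$, and the new fields form a trap of rank $j+1$. \qed

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{main}.}

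If the conclusion failed, Propositions \ref{first} and \ref{step} would give traps of every rank. But the rank of a trap is at most $\dim E$. \qed

\subsection{Proof of Theorem B.}

We use the following classical facts. The map $f$ has Markov partitions $\{M_i\}$ of arbitrarily small diameter, where each $M_i$ is the closure of its interior. The associated coding $\pi\colon\Sigma\to M$ is defined on a mixing sub-shift and satisfies $\pi[i]=M_i$ \cite{R}. By structural stability \cite{S}, for large $k$ the map $f_k$ is conjugate to $f$ by a homeomorphism that tends to the identity. This gives codings $\pi_k\to\pi$ of the maps $f_k$ by the same shift. The measure $\mu_k$ is the image under $\pi_k$ of the Gibbs measure of $\varphi_k\circ\pi_k$, whose Gibbs constants are controlled by the H\"older norm of this potential \cite{Bow,R}. We discard finitely many $k$ whenever convenient.

Take a metric in which $f$ expands in one step. Take balls $W_i$ of a small common radius centered in $M_i$, with the partition much finer than that radius. There are inverse branches $T_{k,x,n}\colon W_{x_n}\to W_{x_0}$ of $f_k^n$ with $\pi_k\circ\tau_{x,n}=T_{k,x,n}\circ\pi_k$, and they contract at a uniform exponential rate. We write $T_{x,n}$ for the branches of $f^n$.

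It follows that the codings $\pi_k$ are uniformly H\"older. So the potentials $\varphi_k\circ\pi_k$ are uniformly H\"older and converge uniformly. Their Gibbs measures have uniform constants, which gives the density bounds of Definition \ref{lps}, and they converge by uniqueness of the limiting Gibbs measure. We keep the notation $\mu_k$ and $\mu$ for them.

For a function $\phi$ on $[i]$, call $\widetilde\phi\in C^r(M)$ an \emph{extension} if $\widetilde\phi\circ\pi_k=\phi$ on $[i]$. Let $\|\phi\|_k$ be the infimum of the $C^r$ norms of the extensions.

\begin{lemma}\label{extend}
There is $C_0$ with the following property. For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for large $k$, every $\phi$ of finite norm has an extension with
$$\|\widetilde\phi\|_{C^r}\leq C_0\|\phi\|_k\qquad\text{and}\qquad|\widetilde\phi|_0\leq\varepsilon\|\phi\|_k+C_\varepsilon|\phi|_0.$$
\end{lemma}

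\begin{proof}
If this fails for some $\varepsilon$, there are counterexamples $\phi_k$ on a fixed $[i]$, along a subsequence, with $\|\phi_k\|_k=1$ and $|\phi_k|_0\to0$. Take extensions $\widetilde\phi_k$ of norm at most $2$. We may assume that they converge together with their derivatives up to order $r_0$. The limit vanishes on $M_i$. So do its derivatives up to order $r_0$, because $M_i$ is the closure of its interior.

Fix a small $\delta>0$. By Taylor's formula, for large $k$ we have $|D^a\widetilde\phi_k|\leq C\delta^{r-a}$ for $0\leq a\leq r_0$ on the $3\delta$-neighborhood of $M_i$. Multiply $\widetilde\phi_k$ by a smooth function that equals $1$ on the $\delta$-neighborhood, vanishes outside the $2\delta$-neighborhood, and has derivatives of order $a\leq r_0+1$ bounded by $C\delta^{-a}$. For large $k$ the product is still an extension. By Leibniz's rule, its $C^r$ norm is at most a constant $C_0$ independent of $\delta$, and its supremum is at most $C\delta^r$. This is a contradiction once $C\delta^r<\varepsilon$.
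\end{proof}

\begin{lemma}\label{smooth}
The norms $\|\cdot\|_k$ contract at every rate $\beta<r\chi(f,\mu)$.
\end{lemma}

\begin{proof}
Lower semi-continuity follows from the Arzel\`a--Ascoli theorem. Property (a) holds because the $\pi_k$ are uniformly H\"older. An extension of $\phi\circ\tau_{x,L}$ is obtained by multiplying $\widetilde\phi\circ T_{k,x,L}$ by a fixed cut-off function supported in $W_{x_L}$. With $L=1$ this gives (b).

Let $\vartheta_L(x)=\sup|DT_{x,L}|$. By the chain rule, for large $k$,
$$\|\phi\circ\tau_{x,L}\|_k\leq C\vartheta_L(x)^r\|\widetilde\phi\|_{C^r}+C_L\max_{a\leq r_0}|D^a\widetilde\phi|_0,$$
where $C$ does not depend on $L$. By interpolation, the last term is at most an arbitrarily small multiple of $\|\widetilde\phi\|_{C^r}$ plus a multiple of $|\widetilde\phi|_0$. Using the extension of Lemma \ref{extend} with $\varepsilon$ small in terms of $L$, we get (c) with $\theta=2CC_0\vartheta_L^r$. For large $L$ we have $\theta\leq\frac12$.

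Finally, cut $T_{x,L}$ into blocks of length $q$. All but a bounded number of them act on very small neighborhoods of the orbit of $\pi x$. Since $Df$ is continuous,
$$\limsup_{L\to\infty}\frac1L\int\log\vartheta_L\,d\mu\leq\frac1q\int\log|Df^q(\pi x)^{-1}|\,d\mu.$$
The right-hand side tends to $-\chi(f,\mu)$ as $q\to\infty$. Thus $\int\log\theta\,d\mu<-L\beta$ for large $L$.
\end{proof}

Trivialize the bundle over each $W_i$. In these frames $A_k\circ\pi_k$ becomes a cocycle on $\Sigma$ with the same exponents, which we still call $A_k$. These cocycles converge uniformly. The norms $\|A_k\circ\tau_{x,1}\|_k$ are bounded, and the same holds for their exterior powers. By \eqref{cd} and Lemma \ref{smooth}, Theorem \ref{main} applies to $\Lambda^iA_k$ for every $i$. So all the sums $\lambda_1+\dots+\lambda_i$ converge, and therefore so does each exponent. \qed

\subsection{Proof of Theorem A and of the Corollary.}

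Since $\chi(f,\mu)>0$, the inequality in Theorem B holds for large $r$. This proves Theorem A. For the Corollary take $A_k=Df_k$ on $TM$. The absolutely continuous invariant measure is the equilibrium state of $-\log|\det Df_k|$, and the measure of maximal entropy is that of the zero potential. \qed

\subsection{Proof of Theorem C.}

We use the reduction of \cite{BGV}. Fix one past for each symbol, and let $G(x)\in\Sig$ be the point with future $x$ and the past chosen for $x_0$. Then
$$A_k(x):=H^{s,k}_{\sigma G(x),\,G(\sigma x)}\,\hat A_k(G(x))=H^{s,k}_{\sigma\hat x,\,G(\sigma x)}\,\hat A_k(\hat x)\,H^{s,k}_{G(x),\,\hat x}.$$
So $A_k$ is a cocycle on $\Sigma$ with the same exponents as $\hat A_k$. These cocycles converge uniformly and have bounded $\alpha$-H\"older constants.

Let every $\|\cdot\|_k$ be the $\alpha$-H\"older norm. It satisfies Definition \ref{norms} with $\rho^\alpha$ in place of $\rho$ and $\theta=\rho^{\alpha L}$ for large $L$. Hence it contracts at every rate $\beta<\alpha\log(1/\rho)$. By \eqref{cd}, Theorem \ref{main} applies to all the exterior powers, and we conclude as before. \qed

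\end{document}
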